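# Local-global principles for certain fibrations with non-cyclic splitting fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a number field and $f:X\to\mathbb P^1_k$ a fibration into rationally connected varieties, for instance a fibration in torsors under a torus. Suppose that the Brauer–Manin obstruction to weak approximation is the only one on the smooth fibres. Assuming Schinzel's hypothesis, we prove the same for $X$ under a condition on the singular fibres, called accessibility, which may fail on a locus of degree $2$. This contains Smeets's theorem on tori quasi-split by an abelian extension and the theorem of Harpaz, Wei and Wittenberg on cyclic splitting fields. It covers every torus quasi-split by a pure extension of odd prime-power degree or by a dihedral extension of odd degree. It also covers general Kummer norm equations with variable coefficients.

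## 1. Introduction

### 1.1. History and results

Throughout, $k$ is a number field, $\bar k$ an algebraic closure, $k^{\rm ab}$ the maximal abelian extension, and $\eta$ the generic point of $\mathbb P^1_k$. A smooth projective variety $Z$ *satisfies* (BM) if $Z(k)$ is dense in $Z(\mathbf A_k)^{\mathrm{Br}(Z)}$. For rationally connected varieties this property is a birational invariant.

**Definition 1.1.** A *fibration* is a morphism $f:X\to\mathbb P^1_k$, with $X$ smooth, projective and geometrically integral, whose geometric generic fibre is rationally connected. It is a *fibration in torsors under* a $k$-torus $T$ if $X_\eta$ compactifies a torsor under $T\times_k\eta$.

One asks whether (BM) passes from the fibres to $X$. For torsors under tori, the fibres satisfy (BM) by Sansuc [Sa, §8]. The unconditional results restrict the number or the degrees of the points with non-split fibre: see [Ha94], [HW], [HWW] and, recently, [AW]. Under Schinzel's hypothesis no such restriction is needed in the following cases.

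- Every fibre is split by an abelian extension, and the smooth fibres satisfy the Hasse principle and weak approximation [CTSS].
- $X$ is given by one of several kinds of norm equation, including equations of prime degree under a condition on the polynomial [We].
- $f$ is a fibration in torsors under a torus quasi-split by $k^{\rm ab}$, and $\mathrm{Br}(X_\eta)$ has generators of a special form. This is the main theorem of Smeets [Sm], recalled in §4.1.
- Every fibre is split by a cyclic extension, or by an extension of prime degree with solvable Galois closure [HWW, Theorem 1.4]. A homogeneous variant of Schinzel's hypothesis suffices there.

For a closed point $m\in\mathbb P^1_k$, let $k_m\subset\bar k$ be its residue field. Put $\Gamma_m=\mathrm{Gal}(\bar k/k_m)$ and $\Gamma_m'=\mathrm{Gal}(\bar k/k_m^{\rm ab})$. Let $Y_m$ be the smooth locus of $X_m$. A *lift* of $\sigma\in\Gamma_m$ is an element of $\pi_1(Y_m,y)$, for some $y\in Y_m(\bar k)$, which maps to $\sigma$. Let $\Sigma_m$ be the set of $\sigma$ having a lift, that is, fixing a geometric component of $X_m$ of multiplicity $1$.

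Each $\beta\in\mathrm{Br}(X_\eta)$ has a residue $\partial_m\beta\in H^1(Y_m,\mathbf Q/\mathbf Z)$, which can be evaluated on lifts.

**Definition 1.2.** A class $\beta\in\mathrm{Br}(X_\eta)$ is *rigid* if, for every $m$ and every $\sigma\in\Sigma_m$, the residue $\partial_m\beta$ takes the same value on all lifts of $\sigma$. Denote this value by $\theta_{m,\beta}(\sigma)$.

A point $m$ is *accessible* if some coset of $\Gamma_m'$ is contained in $\Sigma_m$ and has the property that $\theta_{m,\beta}$ is constant on it for every rigid $\beta$.

Points with split fibre are accessible. Our main result is the following.

**Theorem 1.3.** *Let $f:X\to\mathbb P^1_k$ be a fibration whose fibres over a Hilbert subset of $\mathbb P^1(k)$ satisfy* (BM). *Suppose that the inaccessible points have total degree at most $2$. Assume Schinzel's hypothesis. Then $X$ satisfies* (BM).

Compared with [Sm], the generic fibre is any rationally connected variety, and the splitting fields may be non-abelian. Only the rigid Brauer classes are constrained, and nothing is required over two rational points or over one quadratic point.

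**Remark 1.4.** Call $m$ *transparent* if $\Sigma_m=\Gamma_m$ and $\theta_{m,\beta}$ is a character for every rigid $\beta$. If the non-transparent points have total degree at most $2$, the theorem holds without Schinzel's hypothesis. This extends [HWW, Theorem 1.3(i)], where the remaining fibres are split.

Recall that $K/k$ *quasi-splits* $T$ if $T_K$ is quasi-trivial. The next statement is in [Sm] for cyclic extensions and follows from [HWW] in prime degree.

**Corollary 1.5.** *Let $T$ be a $k$-torus quasi-split by an extension $K/k$ of one of the following types:*

1. *$K/k$ is cyclic;*
2. *$K/k$ has odd degree $n$, and its Galois closure is dihedral of degree $2n$;*
3. *$K=k(a^{1/q})$ has degree $q$, a power of an odd prime.*

*Assume Schinzel's hypothesis. Then the total space of every fibration in torsors under $T$ satisfies* (BM).

**Corollary 1.6.** *Let $X$ be a smooth projective model of*
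$$\prod_{i=1}^n N_{K_i/k}(\mathbf x_i)=P(t)\ne0,$$
*where $P\in k[t]$ and the extensions $K_2,\dots,K_n$ are arbitrary. Suppose that one of the following holds:*

- *$K_1$ is as in Corollary 1.5;*
- *$K_1$ has prime degree $p$ and Galois closure $L$, and for no root $\alpha$ of $P$ is $\mathrm{Gal}(L(\alpha)/k(\alpha))$ a perfect group of order divisible by $p$.*

*Assume Schinzel's hypothesis. Then $X$ satisfies* (BM).

The second condition holds if $\mathrm{Gal}(L/k)=S_p$ and the discriminant of $K_1/k$ is a square in no $k(\alpha)$. For a single norm form of prime degree, see [We].

Call a class of $\mathrm{Br}(X_\eta)$ *vertical* if it comes from $\mathrm{Br}(\eta)$. A class that fails to be rigid at one fibre imposes no condition at any other. When all rigid classes are vertical, arbitrary abelian splitting fields are therefore allowed. Here is an example with a non-constant torus.

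**Corollary 1.7.** *Let $n,r\ge2$ and suppose $\mu_n\subset k$. Let $a_1,\dots,a_r,P\in k[t]$. Suppose that each $a_i$ with $i<r$ has a simple root $\alpha_i$ such that $P(\alpha_i)$ and the $a_j(\alpha_i)$, $j\ne i$, are nonzero and generate a subgroup of order $n^r$ of $k(\alpha_i)^*/k(\alpha_i)^{*n}$. Put $F=k(t)(a_1^{1/n},\dots,a_r^{1/n})$. Assume Schinzel's hypothesis. Then the smooth projective models of*
$$N_{F/k(t)}(\mathbf x)=P(t)$$
*satisfy* (BM).

One would like (BM), under Schinzel's hypothesis, for every fibration in torsors under a torus. We do not prove this, even for all tori split by $k^{\rm ab}$. For instance, we cannot treat $N_{K/k}(\mathbf x)=P(t)$ with $K/k$ biquadratic and $P$ general of large degree. In §5 we show that accessibility is exactly the condition under which the contribution of a Schinzel prime can be controlled by its behaviour in abelian extensions.

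### 1.2. Credits

Forcing a Frobenius element into a non-trivial coset of the commutator subgroup is an idea of Wei [We], developed in [HW, §9]. Correcting Brauer invariants at auxiliary places is due to Harari [Ha94], [Ha97]; it was first combined with Schinzel's hypothesis in [HWW]. The parametrization by norms in §3.1 comes from [CTS] and [HW, §9]. Hilbert sets are handled as in [Sm, §6].

## 2. Generalities on the singular fibres

Fix a fibration $f$. By [GHS], $f$ has a section over $\bar k$ and $X$ is rationally connected. In particular, every $Y_m$ is non-empty.

A closed subgroup of $\Gamma_m$ *splits* $X_m$ if it fixes a geometric component of $Y_m$. Write $k_m((\pi))$ for the completion of $k(t)$ at $m$.

**Lemma 2.1.**

(a) *If $k'/k_m$ is finite and a smooth variety birational to $X_\eta$ has a $k'((\pi))$-point, then $\mathrm{Gal}(\bar k/k')$ splits $X_m$.*

(b) *For rigid $\beta$, the function $\theta_{m,\beta}$ is invariant under conjugation. It is a continuous homomorphism on every subgroup that splits $X_m$.*

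(c) *A vertical class $\beta$ is rigid, and $\theta_{m,\beta}$ is the restriction of a character of $\Gamma_m$.*

*Proof.* (a) By the Lang–Nishimura lemma and properness, the regular scheme $X\times_{\mathbb P^1}\mathrm{Spec}\,k'[[\pi]]$ has a section. This section meets the special fibre at a point of $Y_m(k')$.

(b) The image of $\pi_1(Y_m,y)$ in $\Gamma_m$ is the stabilizer of the geometric component containing $y$. By rigidity, $\partial_m\beta$ factors through this image. Each $\tau\in\Gamma_m$ gives an isomorphism $\pi_1(Y_m,y)\to\pi_1(Y_m,\tau y)$ that respects $\partial_m\beta$ and covers conjugation by $\tau$.

(c) The residue of a vertical class comes from $H^1(k_m,\mathbf Q/\mathbf Z)$. ∎

Let $M$ be a finite set of closed points such that $f$ is smooth over $U=\mathbb P^1_k\setminus M$. Let $B\subset\mathrm{Br}(X_U)$ be a finite subgroup, with dual $\widehat B$. For $x\in X_U(k_v)$, write $\mathrm{inv}(x)\in\widehat B$ for the map $\beta\mapsto\mathrm{inv}_v\beta(x)$.

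For $m\in M$, the residues define homomorphisms $\pi_1(Y_m,y)\to\widehat B$. Let $V_m(\sigma)\subset\widehat B$ be the set of images of the lifts of $\sigma$. Then
$$V_m(\tau\sigma\tau^{-1})=V_m(\sigma),\qquad V_m(\sigma^{-1})=-V_m(\sigma),\qquad 0\in V_m(1).$$

The kernel of $\pi_1(Y_m,y)\to\widehat B$ has open image in $\Gamma_m$, depending only on the geometric component containing $y$. Choose a finite Galois extension $L_m/k_m$ such that $\mathrm{Gal}(\bar k/L_m)$ lies in all these images. Then $V_m(\sigma)$ depends only on the image of $\sigma$ in $G_m=\mathrm{Gal}(L_m/k_m)$. We are free to enlarge $L_m$.

For $u=(u_1,u_2)$, put $\ell_m(u)=u_1-\alpha_mu_2$, where $\alpha_m\in k_m$ is the coordinate of $m$. Put $\ell_\infty(u)=u_2$.

Let $S_0$ be a finite set of places containing the archimedean ones. We require that, outside $S_0$, the $\alpha_m$ are integral, the $L_m/k$ are unramified, and the closure of $M$ in $\mathbb P^1$ is étale. For $v\notin S_0$ and primitive $u\in\mathcal O_v^2$, there is then at most one pair $(m,w)$, with $w\mid v$ a place of $k_m$, such that $w(\ell_m(u))>0$. This $w$ has degree $1$ over $v$.

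**Lemma 2.2.** *If $S_0$ is large enough, the following hold for $v\notin S_0$ and primitive $u\in\mathcal O_v^2$ with $c=[u]\in U(k_v)$.*

(a) *If all $\ell_m(u)$ are units above $v$, some $x\in X_c(k_v)$ has $\mathrm{inv}(x)=0$.*

(b) *If $w(\ell_m(u))=e>0$ and $a\in V_m(\mathrm{Fr}_w)$, some $x\in X_c(k_v)$ has $\mathrm{inv}(x)=ea$.*

(c) *If $w(\ell_m(u))=1$, every $x\in X_c(k_v)$ has $\mathrm{inv}(x)\in V_m(\mathrm{Fr}_w)$.*

*Proof.* Extend $f$ to a flat projective morphism $\mathcal X\to\mathbb P^1_{\mathcal O_{S_0}}$, with $\mathcal X$ smooth over $\mathcal O_{S_0}$. We may assume that $|B|$ is invertible. We may also assume that, away from the closure of $M$, the classes of $B$ extend and the fibres are smooth and geometrically integral. Then (a) follows from the Lang–Weil estimates, Hensel's lemma and $\mathrm{Br}(\mathcal O_v)=0$.

Let $\mathcal X_m$ be the preimage of the closure of $m$, and let $\mathcal Y_m\subset\mathcal X_m$ be the locus where $f$ is smooth. The residues define a $\widehat B$-torsor over $\mathcal Y_m$. For almost all $w$, its geometric components specialize bijectively at $w$. The twist of its reduction by $a$ then has a geometrically irreducible component exactly when $a\in V_m(\mathrm{Fr}_w)$. By Lang–Weil, for almost all $w$, the Frobenius elements $\mathrm{Fr}_{\bar x}\in\widehat B$ of the points $\bar x\in\mathcal Y_m(\mathbf F_w)$ make up exactly $V_m(\mathrm{Fr}_w)$.

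Each such $\bar x$ lifts to a point $x\in X_c(k_v)$ by Hensel's lemma. Any such $x$ meets $\mathcal Y_m$ with multiplicity $e$. Hence $\mathrm{inv}(x)=e\,\mathrm{Fr}_{\bar x}$ by [Ha94, Corollaire 2.4.3], the sign of the residue being normalized accordingly. This proves (b).

If $e=1$, every $x\in X_c(k_v)$ reduces to a regular point of $\mathcal X_m$. For large $S_0$, the complement of $\mathcal Y_m$ in $\mathcal X_m$ is the closure of the singular locus of $X_m$, and so contains no regular point. Thus $x$ reduces to $\mathcal Y_m$, which gives (c). ∎

## 3. Proof of the main result

### 3.1. The choice of the parameter

Schinzel's hypothesis implies the following statement [CTSD, Proposition 4.1].

**(H₁)** *Let $Q_1,\dots,Q_n\in k[s]$ be irreducible. Let $S$ be a finite set of places containing the archimedean ones and those above the primes $p\le[k:\mathbf Q]\sum\deg Q_i$. Suppose that outside $S$ each $Q_i$ is integral with nonzero reduction. Given $s_v\in k_v$ for the finite $v\in S$, there is an $S$-integer $s$, arbitrarily close to the $s_v$ and arbitrarily large at the archimedean places, such that $\sum_{v\notin S}v(Q_i(s))\le1$ for every $i$.*

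Let $E\subset M$ have total degree $2$. Enlarge the $L_m$ for $m\in E$ so that the degrees $[L_m:k_m]$ all equal the same even integer $N$. Put $D=N\sum_{m\in M}\deg m$, and add to $S_0$ the places above the primes $p\le[k:\mathbf Q]D$.

Given a finite set $S\supset S_0$ and vectors $u_v\in k_v^2$ with $[u_v]\in U(k_v)$ for $v\in S$, put
$$\rho_m=\prod_{v\in S}\ \prod_{w\mid v}\mathrm{rec}_w(\ell_m(u_v))\in G_m^{\rm ab}.$$
Here $\mathrm{rec}_w$ is the local reciprocity map, which sends uniformizers to Frobenius elements at unramified places.

**Proposition 3.1.** *Suppose that $\rho_m=1$ for $m\in E$. Then there is $u\in k^2$, with $[u]\in U(k)$, such that:*

1. *$u$ is arbitrarily close to $u_v$ at the finite $v\in S$, and at each archimedean $v$ the same holds for a multiple of $u$ by an element of $k_v^{*2}$;*
2. *$u$ is a primitive vector of $\mathcal O_v^2$ for $v\notin S$;*
3. *for $m\in E$, every place outside $S$ dividing $\ell_m(u)$ splits completely in $L_m$.*

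*Under Schinzel's hypothesis one may also require:*

4. *$\sum_{w\nmid S}w(\ell_m(u))\le1$ for each $m\in M\setminus E$.*

*Proof.* **A parametrization.** Let $m\in E$. Let $\mathcal N$ be the group of idèles of $k_m$ that are local norms from $L_m$ above $S$ and units elsewhere. Let $R$ be the class field of $k_m^*\mathcal N$. Let $\xi$ be the idèle equal to $\ell_m(u_v)$ above each $v\in S$ and to $1$ elsewhere.

Since $\rho_m=1$, the Artin symbol of $\xi$ is trivial on $R\cap L_m$. By Chebotarev's theorem, there is a place $w_m$, of degree $1$ over some $v_m\notin S$, which splits completely in $L_m$ and whose Frobenius in $R$ is the inverse of this symbol. We take the $v_m$ distinct. The product of $\xi$ and a uniformizer at $w_m$ lies in $b_m\mathcal N$ for some $b_m\in k_m^*$. Thus $\ell_m(u_v)/b_m$ is a local norm for $v\in S$, and the divisor of $b_m$ outside $S$ is $w_m$.

Put $K=\prod_{m\in E}k_m$, $L=\prod_{m\in E}L_m$ and $b=(b_m)$. The map $\ell_E=(\ell_m)_{m\in E}:k^2\to K$ is an isomorphism, and it remains one integrally outside $S_0$. For $z=(z_m)\in L$, set
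$$u(z)=\ell_E^{-1}\bigl(b\,N_{L/K}(z)\bigr).$$
This map is homogeneous of degree $N$. For $v\in S$, choose $z_v\in L\otimes k_v$ with $u(z_v)=u_v$.

Put $S^+=S\cup\{v_m:m\in E\}$ and $z_{v_m}=1$. At $v_m$, the vector $u(1)$ is primitive, and $(m,w_m)$ is the only pair at which one of our linear forms fails to be a unit.

**The polynomials.** Define forms on the $k$-vector space $L$ by
$$P_m(z)=N_{L_m/k}(z_m)\quad(m\in E),\qquad P_m(z)=N_{k_m/k}\,\ell_m(u(z))\quad(m\notin E).$$
Their product $\mathcal P$ has degree $D$.

Over $\bar k$, the space $L$ has coordinates $z_{ij}$, with $i\in\{1,2\}$ and $1\le j\le N$. For $m\in E$, the form $P_m$ is a product of distinct coordinates. For $m\notin E$, it is a product of factors
$$c_1\prod_jz_{1j}+c_2\prod_jz_{2j},\qquad c_1c_2\ne0,$$
one for each geometric point of $m$. These factors are irreducible and pairwise non-proportional. The Galois group permutes the factors of each $P_m$ transitively. Hence the $P_m$ are irreducible over $k$ and pairwise coprime.

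The same description holds modulo every $v\notin S^+$. Since $|\mathbf F_v|>D$, the form $\mathcal P$ takes a unit value on $\mathcal O_L\otimes\mathcal O_v$.

**A line.** Choose an $S^+$-integral $z_0\in L$ close to $z_v$ at the finite places of $S^+$. Then $\mathcal P(z_0)\ne0$. The polynomials $P_m(z_0+sy)\in k[s,y]$ are irreducible and pairwise coprime. Indeed, this holds after inverting $s$, by a change of variables, and none of them is divisible by $s$.

Choose $z_1\in\mathcal O_L$ such that:

- $\mathcal P(z_1)$ is a unit at the places outside $S^+$ dividing $\mathcal P(z_0)$;
- a positive real multiple of $z_1$ is close to $(z_v)_{v\mid\infty}$;
- the polynomials $Q_m(s)=P_m(z_0+sz_1)$ have degree $\deg P_m$, and are irreducible and pairwise coprime.

The first two conditions hold on a subset of $\mathcal O_L$ of positive density. The third excludes a thin set, which has density zero [Se, §13.1]. So $z_1$ exists.

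The polynomial $Q=\prod Q_m$ is separable. Outside $S^+$ it is integral, with unit constant term or unit leading coefficient. Let $S'$ be the set of places outside $S^+$ dividing its discriminant or its leading coefficient. For $v\in S'$, choose $s_v\in\mathcal O_v$ such that $Q(s_v)$ is a unit. For the finite $v\in S^+$, put $s_v=0$.

**Conclusion.** Take $s\in k$ integral outside $S^+\cup S'$, close to the $s_v$, and large at the archimedean places. Put $z=z_0+sz_1$ and $u=u(z)$. Property (1) holds because $N$ is even.

At the places $v_m$, properties (2) and (3) were noted above. At $v\notin S^+$, the element $s$ is at most a simple root of $Q$ modulo $v$. So at most one coordinate $z_{ij}$ vanishes modulo $v$. It follows that $u$ is primitive, and that any prime of $L_m$ above $v$ dividing $z_m$ has degree $1$ over $v$. As $L_m/k_m$ is Galois, this proves (3).

Under Schinzel's hypothesis, choose $s$ by applying (H₁) to the $Q_m$ with $m\notin E$. These $Q_m(s)$ are units at $S'$ and at the places of $S^+\setminus S$, so (4) follows. ∎

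### 3.2. The proof

Let $(x_v)\in X(\mathbf A_k)^{\mathrm{Br}(X)}$ be the point to be approximated at a finite set of places $S$. Choose a set $E$ of closed points, of total degree $2$, containing all inaccessible points.

The group $\mathrm{Br}(X_\eta)/\mathrm{Br}(\eta)$ is finite. Choose $M\supset E$ and a finite subgroup $B\subset\mathrm{Br}(X_U)$ mapping onto it. By Harari's specialization theorem [HW, Proposition 4.1], $B$ maps onto $\mathrm{Br}(X_c)/\mathrm{Br}(k)$ for all $c$ in a Hilbert set $\mathcal H$. We may shrink $\mathcal H$ so that these fibres satisfy (BM). Enlarging $M$ and shrinking $\mathcal H$ again, we may assume that $\mathcal H$ is the set of $c\in U(k)$ over which a given connected Galois étale cover of $U$ has connected fibre. Choose $L_m$ and $S_0$ as in §§2 and 3.1.

Let $H\subset\widehat B$ be the subgroup generated by the differences
$$a'-a,\qquad a,a'\in V_m(\sigma),\quad m\in M,\quad \sigma\in G_m.$$
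Its annihilator consists exactly of the rigid classes in $B$. For $m\in M\setminus E$, accessibility therefore gives $\sigma_m\in G_m$ and $a_m\in V_m(\sigma_m)$ such that
$$\emptyset\ne V_m(\sigma)\subset a_m+H\qquad\text{for all }\sigma\in\sigma_m[G_m,G_m].\tag{3.1}$$

**Step 1: the formal lemma.** Since $\mathrm{Br}(X)/\mathrm{Br}(k)$ is finite, we may assume that $x_v\in X_U(k_v)$ for all $v$. Consider
$$Z=\{(x,u)\in X_U\times(\mathbb A^2\setminus0):f(x)=[u]\}.$$
It is birational to $X\times\mathbb P^1$, so its unramified Brauer group is $\mathrm{Br}(X)$. Apply Harari's formal lemma [Ha94, Corollaire 2.6.1] on $Z$ to the classes of $B$ and to the classes $\mathrm{Cor}_{k_m/k}(\ell_m(u),\chi)$, where $m\in M$ and $\chi$ is a character of $G_m$.

We obtain a finite set $S_1\supset S\cup S_0$ and points $(x_v,u_v)\in Z(k_v)$ for $v\in S_1$, with $x_v$ unchanged for $v\in S$, at which the invariants of each of these classes sum to zero. Thus
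$$\sum_{v\in S_1}\mathrm{inv}(x_v)=0,$$
and all the $\rho_m$, computed over $S_1$, are trivial.

**Step 2: auxiliary places.** Make a list of triples $(m,\sigma,a)$ with $a\in V_m(\sigma)$, as follows.

- For each $m\in M\setminus E$, take one copy of $(m,\sigma_m^{-1},-a_m)$.
- For each $m\in M$, $\sigma\in G_m$ and $a\in V_m(\sigma)$, take $|B|$ copies of $(m,\sigma,a)$ and $|B|$ copies of $(m,\sigma^{-1},-a)$.

Call the triples of the second kind *reserves*. By Chebotarev's theorem, we can attach to each triple its own place $v\notin S_1$, with a place $w\mid v$ of $k_m$ of degree $1$ whose Frobenius is conjugate to $\sigma$. Choose a primitive $u_v\in\mathcal O_v^2$ with $w(\ell_m(u_v))=1$.

Next fix $[u_0]\in\mathcal H$. Choose finitely many further places at which the cover has good reduction, $u_0$ is primitive and all $\ell_m(u_0)$ are units. Choose them so that their Frobenius classes in the fibre over $[u_0]$ exhaust the conjugacy classes of the Galois group. Put $u_v=u_0$ at these places. No proper subgroup of a finite group meets every conjugacy class, so every point of $U(k)$ close to $[u_0]$ at these places lies in $\mathcal H$.

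Let $S_2$ consist of $S_1$ and all the new places. The reserves cancel in pairs in $G_m^{\rm ab}$. Computed over $S_2$, we therefore have $\rho_m=1$ for $m\in E$ and $\rho_m=\sigma_m^{-1}$ for $m\notin E$.

**Step 3: the fibre.** Apply Proposition 3.1 to $S_2$, and put $c=[u]\in\mathcal H$. For $m\notin E$, global reciprocity gives
$$\prod_{w\nmid S_2}\mathrm{Fr}_w^{\,w(\ell_m(u))}=\sigma_m\quad\text{in }G_m^{\rm ab}.\tag{3.2}$$

We now choose points $x'_v\in X_c(k_v)$. For $v\in S_1$, the implicit function theorem gives $x'_v$ close to $x_v$, with the same invariants. At the other places we use Lemma 2.2.

- At the place attached to $(m,\sigma,a)$, take $\mathrm{inv}(x'_v)=a$. These places contribute $-\sum_{m\notin E}a_m$ in total.
- Where all $\ell_m(u)$ are units, take $\mathrm{inv}(x'_v)=0$.
- Do the same below a place $w\nmid S_2$ dividing $\ell_m(u)$ with $m\in E$. This is possible because $\mathrm{Fr}_w=1$ and $0\in V_m(1)$.
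- For $m\notin E$, at most one place $w\nmid S_2$ divides $\ell_m(u)$, and it does so with multiplicity $1$. By (3.2) and (3.1), we can take $\mathrm{inv}(x'_v)\in a_m+H$ there. If there is no such place, then $\sigma_m\in[G_m,G_m]$, and (3.1) gives $0\in a_m+H$.

It follows that $h=\sum_v\mathrm{inv}(x'_v)$ belongs to $H$.

**Step 4: the correction.** Write $-h$ as a sum of at most $|B|$ generators $a'-a$ of $H$, with $a,a'\in V_m(\sigma)$. For each term, take a different reserve of type $(m,\sigma,a)$. At its place, use Lemma 2.2(b) to replace $x'_v$ by a point with invariant $a'$.

The resulting adelic point of $X_c$ is orthogonal to $B$, hence to $\mathrm{Br}(X_c)$. It is close to $(x_v)$ at $S$. Since $X_c$ satisfies (BM), Theorem 1.3 follows. ∎

### 3.3. On Remark 1.4

Suppose that every $m\notin E$ is transparent. Take $\sigma_m=1$ and $a_m=0$, and use only the unconditional part of Proposition 3.1.

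For $m\notin E$ and each $w\nmid S_2$ with $e_w=w(\ell_m(u))>0$, choose $a_w$ in the non-empty set $V_m(\mathrm{Fr}_w)$. Lemma 2.2(b) gives a local point with invariant $e_wa_w$. For rigid $\beta\in B$, the function $\theta_{m,\beta}$ is a character of $G_m$, so (3.2) gives $\sum_we_wa_w(\beta)=0$. Hence $\sum_we_wa_w\in H$, and Step 4 applies.

## 4. Applications

### 4.1. Smeets's theorem

In [Sm], $T$ is quasi-split by $k^{\rm ab}$, and there is an open set $X^\circ\supset X_\eta$, smooth and surjective over $\mathbb A^1_k$, with a section over $k^{\rm ab}$. The hypothesis is that $\mathrm{Br}(X_\eta)$ is generated by the vertical classes, the classes of $\mathrm{Br}(X^\circ)$, and the classes killed by $k^{\rm ab}$.

Let $m\in\mathbb A^1_k$. The section gives a point $y\in X_m^\circ(k_m^{\rm ab})$, and hence a lift of every element of $\Gamma_m'$. For each of the three kinds of generator, the residue pulls back to zero at $y$. Thus $\Gamma_m'\subset\Sigma_m$, and every $\theta_{m,\beta}$ vanishes on $\Gamma_m'$. Only $\infty$ can be inaccessible, so Theorem 1.3 applies.

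### 4.2. Criteria for accessibility

Fix $m$, and let $G$ be a finite quotient of $\Gamma_m$ whose kernel splits $X_m$. Call a subgroup of $G$ *good* if its preimage splits $X_m$. Call an element good if it generates a good subgroup. Subgroups and conjugates of good subgroups are good.

**Proposition 4.1.** *The point $m$ is accessible in each of the following cases.*

(i) *Some coset of $[G,G]$ consists of good elements, and every rigid class is vertical.*

(ii) *$G=N\langle\sigma\rangle$, where $N$ is a cyclic normal subgroup and $\sigma$ is good.*

(iii) *$G$ is abelian, and its quotient by the subgroup generated by the good elements is cyclic.*

(iv) *Some coset of $[G,G]$ consists of good elements, and every Sylow subgroup is cyclic or good.*

Both cases of [HWW, Theorem 1.4] fall under (ii). Case (iii) applies when $X_m$ is split by several abelian extensions with cyclic intersection.

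*Proof.* Case (i) follows from Lemma 2.1(c).

For the other cases, fix a rigid $\beta$ and put $\theta=\theta_{m,\beta}$. By Lemma 2.1(b), $\theta$ is a conjugation-invariant character of $\ker(\Gamma_m\to G)$. Dividing $\Gamma_m$ by the kernel of this character gives a finite central extension
$$1\to Z\to\widetilde G\to G\to1.$$
Call an element of $\widetilde G$ good if its image is. Then $\theta$ is a class function on the good elements of $\widetilde G$. It is injective on $Z$, and is a homomorphism on the preimage of each good subgroup.

(ii) Lift $\sigma$ to $\Gamma_m$. The preimage $\widetilde N$ of $N$ is abelian, being a central extension of a cyclic group. The map $n\mapsto n\sigma n^{-1}\sigma^{-1}$ is an endomorphism of $\widetilde N$. Its image is normal in $\widetilde G$ with abelian quotient, so
$$[\widetilde G,\widetilde G]=\{n\sigma n^{-1}\sigma^{-1}:n\in\widetilde N\}.\tag{4.1}$$
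Hence $[\widetilde G,\widetilde G]\sigma$ is the conjugacy class of $\sigma$. It consists of good elements, and $\theta$ is constant on it.

(iii) Let $g\in\widetilde G$ be good and let $h\in\widetilde G$. Then $hgh^{-1}=zg$ for some $z\in Z$. Applying $\theta$ gives $\theta(z)=0$, so $z=1$. Good elements are thus central, and $\widetilde G$ is cyclic modulo its centre. It is therefore abelian, and $\theta$ vanishes on $\Gamma_m'$.

(iv) Let $P$ be a Sylow subgroup of $G$, with preimage $\widetilde P$. We claim that some character $\chi$ of $\widetilde P$ agrees with $\theta$ on the good elements. If $P$ is good, take $\chi=\theta$. If $P$ is cyclic, its good elements form a good subgroup. The restriction of $\theta$ to the preimage of that subgroup extends to the abelian group $\widetilde P$.

For good $g\in\widetilde G$, the transfer of $g$ to $\widetilde P$ is a product of good elements $h_i^{-1}g^{n_i}h_i\in\widetilde P$, with $\sum n_i=[G:P]$. Hence
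$$\chi(\mathrm{Ver}(g))=[G:P]\,\theta(g).$$
The indices $[G:P]$ have no common factor. So $\theta$ agrees on good elements with a character of $\widetilde G$, and is constant on any coset of $\Gamma_m'$ above the given one. ∎

### 4.3. Constant tori

*Proof of Corollary 1.5.* Fix $m$. If $k'/k_m$ contains a conjugate of $K$, every $T$-torsor over $k'((\pi))$ is trivial. By Lemma 2.1(a), $\mathrm{Gal}(\bar k/k')$ then splits $X_m$.

In cases (1) and (2), let $G$ be the group by which $\Gamma_m$ acts on $\mathrm{Hom}_k(K,\bar k)$. Point stabilizers are good. Either $G$ is cyclic, or it is generated by a cyclic normal group of rotations and a reflection. The reflection has a fixed point because $n$ is odd. Proposition 4.1(ii) applies.

In case (3), let $p$ be the prime dividing $q$. Write $a=(a')^{q/q'}$, with $a'\in k_m$ and $q'\mid q$ minimal. If $q'=1$, the fibre is split. Otherwise $a'$ is not a $p$-th power, so $x^{q'}-a'$ is irreducible over $k_m$. Its Galois group $G$ is a transitive group of affine maps of $\mathbf Z/q'$, with good point stabilizers.

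Let $N$ be the group of translations in $G$. Choose $\sigma:x\mapsto\lambda x+\mu$ generating the cyclic group $G/N$. If $N=\mathbf Z/q'$ or $\lambda\not\equiv1\pmod p$, we can choose $\sigma$ with a fixed point and apply (ii).

There remains the case $N=p^j\mathbf Z/q'$, with $j\ge1$, and $\lambda\equiv1\pmod p$. Transitivity forces $p\nmid\mu$. Lift $\lambda$ and $\mu$ to integers. Then
$$\sigma^i(x)=\lambda^ix+\mu_i,\qquad \mu_i=\mu(1+\lambda+\dots+\lambda^{i-1}),\qquad v_p(\mu_i)=v_p(i).$$
In particular $\sigma$ is a $q'$-cycle, and $\mu_{p^j}$ generates $N$. So the good element $\tau:x\mapsto\lambda^{p^j}x$ belongs to $G$, and
$$[G,G]=(\lambda-1)N=(\lambda^{p^j}-1)\mathbf Z/q'.$$
Since $g\tau g^{-1}(x)=\lambda^{p^j}x+(1-\lambda^{p^j})g(0)$, the conjugacy class of $\tau$ is the whole coset $[G,G]\tau$.

Every translation is by some $\mu_i$. If it commutes with $\sigma$, then $(\lambda-1)\mu_i\equiv0$, so $\lambda^i\equiv1$ and the translation equals $\sigma^i$. Formula (4.1), whose proof did not require $\sigma$ to be good, now shows that $[\widetilde G,\widetilde G]\to[G,G]$ is bijective. The conjugacy class of a lift of $\tau$ is therefore a whole coset of $[\widetilde G,\widetilde G]$, and $\theta$ is constant on it. So $m$ is accessible. ∎

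*Proof of Corollary 1.6.* The equation defines a fibration in torsors under a torus quasi-split by $K_1$. This settles the first case.

In the second case, choose a model containing the given affine variety. Its fibres are split except over $\infty$ and the roots of $P$. At a root $\alpha$, take $G=\mathrm{Gal}(L(\alpha)/k(\alpha))\subset S_p$.

A subgroup of order prime to $p$ has orbits whose lengths have no common factor. If $k'$ is its fixed field, the norm map from $K_1\otimes_kk'((\pi))$ is thus surjective, so the subgroup is good. In particular, the fibre is split if $p\nmid|G|$. If $|G|=p$, we apply (ii).

Otherwise $G$ is primitive and non-abelian. Its non-trivial normal subgroup $[G,G]$ is then transitive, and so contains all Sylow $p$-subgroups. By hypothesis $[G,G]\ne G$. A non-trivial coset contains no $p$-cycle, and hence consists of good elements. The Sylow $p$-subgroups are cyclic and the others are good, so (iv) applies. Only $\infty$ can be inaccessible. ∎

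**Example 4.2.** Let $K/k$ be quartic with dihedral Galois closure of degree $8$, and consider $N_{K/k}(\mathbf x)=P(t)$. By Bartels's theorem (see [HWW, §2]), every class of $\mathrm{Br}(X_\eta)$ is vertical. The proper subgroups of the dihedral group are abelian and fall under (i). The full group falls under (ii). Thus Schinzel's hypothesis gives (BM) for every nonzero $P$.

### 4.4. Non-constant tori

*Proof of Corollary 1.7.* We verify Proposition 4.1(i) at every point $m$.

Let $k'/k_m$ be the abelian extension obtained by adjoining $n$-th roots of $-1$ and of the leading coefficients of $a_1,\dots,a_r,P$ in $k_m((\pi))$. Over $k'((\pi))$, the algebra $F$ becomes a product of copies of $k'((\pi^{1/e}))$ for some $e\mid n$, and $P$ becomes a norm. By Lemma 2.1(a), $X_m$ is split by an abelian extension. It remains to show that every rigid class $\beta$ is vertical.

The hypothesis at $\alpha_1$ shows that $\Lambda=\mathrm{Gal}(F/k(t))$ is a product $\Lambda_1\times\dots\times\Lambda_r$ of cyclic groups of order $n$, dual to the $a_i$. Let $T$ be the norm-one torus of any extension with group $\Lambda$. For a torsor under $T$, the unramified Brauer group modulo constants injects into
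$$H^2(\Lambda,\widehat T)=H^3(\Lambda,\mathbf Z)=\mathrm{Hom}\bigl({\textstyle\bigwedge^2}\Lambda,\mathbf Q/\mathbf Z\bigr).\tag{4.2}$$
Over a number field this injection is bijective; see [HWW, §2.1].

Take $B\ni\beta$ mapping onto $\mathrm{Br}(X_\eta)/\mathrm{Br}(\eta)$, and take $M$ containing the points defined by the $\alpha_i$. For each pair $i<j$, Chebotarev's theorem gives infinitely many places $w_{ij}$ of $k(\alpha_i)$, of degree $1$ over places $v_{ij}$ of $k$, such that:

- $a_j(\alpha_i)$ is a unit generating $\mathbf F_{w_{ij}}^*/\mathbf F_{w_{ij}}^{*n}$;
- $P(\alpha_i)$ and the $a_l(\alpha_i)$ with $l\ne i,j$ are $n$-th powers of units.

Choose the $v_{ij}$ distinct, outside $S_0$, and of large residue characteristic. Hilbert sets satisfy weak approximation. So we can choose $c\in U(k)$ such that $w_{ij}(c-\alpha_i)=1$ for all pairs, the specialization $F_c/k$ has group $\Lambda$, and $B$ maps onto $\mathrm{Br}(X_c)/\mathrm{Br}(k)$. Comparing orders using (4.2), we see that the specialization map
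$$\mathrm{Br}(X_\eta)/\mathrm{Br}(\eta)\to\mathrm{Br}(X_c)/\mathrm{Br}(k)$$
is bijective. Let $\delta$ be the class in (4.2) of the restriction of $\beta$ to $X_c$.

At $v=v_{ij}$, the decomposition group of $F_c/k$ is $\Lambda_i\times\Lambda_j$. The local extension is the maximal abelian extension of exponent $n$. Its norm group $k_v^{*n}$ contains $P(c)$, so the torsor has a $k_v$-point $x$.

By rigidity and Lemma 2.2(c), $\beta$ is constant on $X_c(k_v)$. For $\tau\in T_c(k_v)$, we have $\beta(\tau x)-\beta(x)=\pm\,\tau\cup\delta$. Tate–Nakayama duality shows that $\delta$ vanishes in $H^2(k_v,\widehat T_c)$. Inflation from the decomposition group is injective, so $\delta$ vanishes on $\bigwedge^2(\Lambda_i\times\Lambda_j)$. These subgroups generate $\bigwedge^2\Lambda$. Hence $\delta=0$, and $\beta$ is vertical. ∎

## 5. A remark on Schinzel's hypothesis

The proof uses only one fact about the Frobenius of a prime supplied by (H₁): reciprocity determines it in abelian extensions of $k_m$. By (3.1), this is enough at an accessible point. At an inaccessible point it is never enough.

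Keep the notation of §2, with $B$ mapping onto $\mathrm{Br}(X_\eta)/\mathrm{Br}(\eta)$. Let $B_0\subset B$ be the subgroup of rigid classes.

**Proposition 5.1.** *Let $m\in M$ be inaccessible. Let $R/k_m$ be finite abelian, let $\tau\in\mathrm{Gal}(R/k_m)$, and let $a\in\mathrm{Hom}(B_0,\mathbf Q/\mathbf Z)$. There is a set of places $w$ of $k_m$ of positive density, all with Frobenius $\tau$ in $R$, having the following property. If $v$ lies below $w$ and $u\in\mathcal O_v^2$ is primitive with $w(\ell_m(u))=1$, then no $x\in X_{[u]}(k_v)$ satisfies $\mathrm{inv}(x)|_{B_0}=a$.*

*Proof.* Choose a coset $C$ of $\Gamma_m'$ above $\tau$. Every rigid class is the sum of a class of $B_0$ and a vertical class. Since $m$ is inaccessible, Lemma 2.1(c) gives $\sigma\in C$ such that either $\sigma\notin\Sigma_m$, or $\theta_{m,\beta}(\sigma)\ne a(\beta)$ for some $\beta\in B_0$. Take the places of degree $1$ outside $S_0$ whose Frobenius in $RL_m$ is conjugate to $\sigma$, and apply Lemma 2.2(c). ∎
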